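\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Griffiths Singularities in Random Fields]{Griffiths Singularities in the Random Field Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the random field Ising model on $\Z^d$, $d\geq2$, has Griffiths singularities. For a Gaussian field of any strength, the local magnetization is almost surely nowhere analytic, in the uniform field and in the temperature, at and below the critical temperature of the pure model. Above that temperature it is analytic. For an arbitrary field distribution, the same threshold governs the analyticity of the averaged overlap between two values of the field.

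We also find a singularity of the quenched pressure. If the field distribution is bounded below, as are the bimodal and uniform laws, then the pressure cannot be continued through the value of the uniform field that cancels the bottom of the support. This holds at low temperature, for all couplings outside a set of capacity zero.
\end{abstract}


\maketitle

\section{Introduction}

In this paper, we study how the random field Ising model depends on its parameters. The model is defined on $\Z^d$, $d\geq2$, by the Hamiltonians
\begin{equation}\label{E: hamiltonian}
\mathscr H_\Lambda(\sigma)=-J\sum_{xy\cap\Lambda\neq\emptyset}\sigma_x\sigma_y-\sum_{x\in\Lambda}(h+\eta_x)\sigma_x,\qquad\sigma_x\in\{-1,1\}.
\end{equation}
Here $\Lambda$ is finite, the first sum runs over nearest-neighbor edges, $J>0$, and $h\in\R$. The environment $\eta$ consists of i.i.d.\ real random variables. We assume that their law $\nu$ has finite mean and is not a point mass, and we denote its support by $S$. Let $Z_\Lambda$ be the partition function with plus boundary conditions at inverse temperature $\beta$, and let $\langle\cdot\rangle_{\beta,h,\eta}$ be the infinite-volume plus state. We consider the \emph{local magnetization}, the \emph{overlap}, and the \emph{pressure}:
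\begin{gather*}
m_x(\beta,h;\eta)=\langle\sigma_x\rangle_{\beta,h,\eta},\qquad
q_\beta(h,h')=\E[m_0(\beta,h;\eta)\,m_0(\beta,h';\eta)],\\
\psi(\beta,h,J)=\lim_{\Lambda\uparrow\Z^d}|\Lambda|^{-1}\E[\log Z_\Lambda],
\end{gather*}
where the limit is taken along cubes. Throughout, $\beta_c$ is the critical inverse temperature of the \emph{pure} model $\eta\equiv0$.

The model goes back to Imry and Ma \cite{IM}. Weak disorder preserves the first-order transition when $d\geq3$ \cite{BK} and removes it when $d=2$ \cite{AW}. For planar Gaussian fields, correlations even decay exponentially at every temperature \cite{DX,AHP}.

Heuristically, the pure transition should still leave a trace. If $-h\in S$, then there are arbitrarily large boxes in which the total field $h+\eta_x$ nearly vanishes. For $\beta\geq\beta_c$, such boxes respond to a change of $h$ more and more abruptly as they grow. They are too rare to cause a discontinuity, but one expects them to destroy analyticity. Griffiths \cite{G} proved a statement of this kind for the diluted ferromagnet in 1969, and singularities caused by rare regions carry his name.

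These singularities are believed to be typical of disordered systems, but proofs have been confined to special models; see the discussions in \cite{GHM,GG}. Apart from diluted ferromagnets, the examples include a one-dimensional system with long-range random couplings \cite{COT} and a pinning model with infinitely strong disorder \cite{GG}. Griffiths' argument uses the Lee--Yang theorem, which confines all zeros of the partition function to one line and thereby prevents cancellations. A random field destroys this property. For \eqref{E: hamiltonian}, nonanalytic contributions of rare regions have been computed by the replica method \cite{PD,Do}. The rigorous results go in the other direction. In particular, von Dreifus, Klein, and Perez \cite{DKP} proved that the magnetization and the quenched correlation functions of disordered spin systems are infinitely differentiable at high temperature or in strong fields. We are not aware of an earlier proof that \eqref{E: hamiltonian} has a Griffiths singularity.

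Our purpose is to give such a proof and to find the temperature at which the singularities appear.

\subsection{Singularities of the Local Magnetization}

The first result concerns a typical realization of the environment. It involves no restriction on the strength of the disorder.

\begin{theorem}\label{T: local}
Assume that $\nu$ is not purely atomic.
\begin{itemize}
\item[(i)] Let $\beta\geq\beta_c$. Almost surely, $h\mapsto m_0(\beta,h;\eta)$ is analytic at no point of $-S$.
\item[(ii)] Let $S=\R$ and $h\in\R$. Almost surely, $\beta\mapsto m_0(\beta,h;\eta)$ is analytic at no point of $[\beta_c,\infty)$.
\end{itemize}
\end{theorem}

The condition $\beta\geq\beta_c$ is sharp. This follows from an inequality of Ding, Song, and Sun \cite{DSS} and the known connection between mixing and analyticity \cite{DS,SS}. Since our fields may be unbounded, we include a proof in the appendix.

\begin{prop}\label{P: high temperature}
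Each point of $(0,\beta_c)\times\R$ has a complex neighborhood to which the functions $(\beta,h)\mapsto m_0(\beta,h;\eta)$, $\eta\in\R^{\Z^d}$, extend holomorphically with a common bound.
\end{prop}

The two statements together identify the Griffiths region of the Gaussian model.

\begin{corollary}
Let $\nu$ be Gaussian with positive variance. For fixed $\beta$, the function $h\mapsto m_0$ is almost surely analytic everywhere if $\beta<\beta_c$ and nowhere if $\beta\geq\beta_c$. For fixed $h$, the singular set of $\beta\mapsto m_0$ almost surely equals $[\beta_c,\infty)$.
\end{corollary}

\subsection{Singularities of Averaged Quantities}

Averaging over the environment could in principle erase these singularities. The next theorem shows that the overlap retains them. It also applies to discrete laws.

\begin{theorem}\label{T: overlap}
For every $\nu$, the overlap $q_\beta$ is real analytic on $\R^2$ if and only if $\beta<\beta_c$. More precisely:
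\begin{itemize}
\item[(i)] If $\beta\geq\beta_c$ and $h_0\in-S$, then $q_\beta$ is not analytic at $(h_0,h_0)$.
\item[(ii)] If $\nu=\frac12(\delta_\epsilon+\delta_{-\epsilon})$ with $0<\epsilon<2dJ$ and $\beta$ is large enough, then $q_\beta$ is also not analytic at $(0,0)$.
\end{itemize}
\end{theorem}

The pressure is harder to treat, since different rare regions contribute to it with different signs. We are able to exclude cancellation at the edge of the support. Recall that a \emph{polar} set, that is, a set of logarithmic capacity zero, has Hausdorff dimension zero.

\begin{theorem}\label{T: pressure}
There is a $K_0=K_0(d)$ with the following property. Assume that $a_*=\inf S>-\infty$, and fix $\beta>0$. Then, for all $J\geq K_0/\beta$ outside a polar set, the restriction of $h\mapsto\psi(\beta,h,J)$ to $[-a_*,\infty)$ has no analytic continuation to a neighborhood of $-a_*$.
\end{theorem}

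For the symmetric bimodal law on $\{\pm\epsilon\}$ and the uniform law on $[-\epsilon,\epsilon]$, this gives singularities at $h=\pm\epsilon$. The theorem holds for every $\epsilon>0$, and it includes $d=2$. Its closest predecessor is the theorem of Isakov \cite{I}, extended by Friedli and Pfister \cite{FP}, that the pressure of the pure model cannot be continued through the first-order transition at low temperature.

\begin{remark}
Our results on the pressure are less complete than those on $m_0$ and $q_\beta$. We do not prove that the exceptional set in Theorem \ref{T: pressure} is empty, and we do not reach all $\beta\geq\beta_c$. Nor do we decide whether the pressure is singular between the edges of $-S$, or anywhere in the planar Gaussian model.
\end{remark}

\tableofcontents

\section{Rare Regions and the Local Magnetization}\label{S: local}

This section contains the proof of Theorem \ref{T: local}. We use the FKG and GKS inequalities and the basic theory of Gibbs states as in \cite{FV}, together with three facts about the pure model.
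\begin{itemize}
\item[(F1)] In a uniform field $s\neq0$, the pressure is analytic in $s$ and the Gibbs state is unique \cite{LY,FV}. We write $m(s)$ for its magnetization.
\item[(F2)] If $\beta\geq\beta_c$, then $m(s)\geq cs^{1/3}$ for some $c>0$ and all small $s>0$ \cite{ABF}.
\item[(F3)] If $\beta>\beta_c$, then the zero-field state with free boundary conditions is $\frac12(\mu^++\mu^-)$ \cite{Bo,Ra}. The states $\mu^\pm$ are translation invariant and mixing, with magnetizations $\pm m^*(\beta)$, where $0<m^*(\beta)<1$.
\end{itemize}

\subsection{Reduction to a Normal Family}

Let $t$ stand for either $h$ or $\beta$, with the other parameter fixed. Let $D$ be an open disc centered on the real axis. When $t=\beta$, assume that $D$ lies in the right half-plane. We say that a function \emph{extends to $D$} if it agrees on $D\cap\Q$ with a holomorphic function on $D$, and we use the same convention for meromorphic extensions. Let $\mathcal A_D$ be the set of $\eta$ for which $m_0(\cdot\,;\eta)$ has a bounded extension to $D$. This is a Borel set, since the holomorphic functions with a given bound form a compact family.

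Write $\eta^{x,a}$ for the environment $\eta$ with $\eta_x$ replaced by $a$, and define the odds
\[
\rho_x(t;\eta)=\frac{1+m_x(t;\eta^{x,0})}{1-m_x(t;\eta^{x,0})}\in(0,\infty).
\]
Changing the field at $x$ from $0$ to $a$ tilts the state by $e^{\beta a\sigma_x}$. Hence
\begin{equation}\label{E: odds}
m_x(t;\eta^{x,a})=\frac{\rho_x(t;\eta)e^{2\beta a}-1}{\rho_x(t;\eta)e^{2\beta a}+1}.
\end{equation}
The main step is to pass from analyticity with positive probability to a statement that is uniform over a dense set of environments.

\begin{prop}\label{P: normal}
Assume that $\nu$ is not purely atomic and $\P(\mathcal A_D)>0$. Then there is a normal family $\mathcal R$ of meromorphic functions on $D$ such that the set
\[
\mathcal X=\{\xi\in S^{\Z^d}\mid\rho_0(\cdot\,;\xi)\text{ extends to a member of }\mathcal R\}
\]
is dense in $S^{\Z^d}$ for the product topology.
\end{prop}

Here is the idea. A prescribed pattern occurs around some distant site $x$, whose influence on $m_0$ is tiny. A bound on $m_0$ therefore gives no useful bound on $\rho_x$ directly. However, $m_0$ is a M\"obius function of $\rho_xe^{2\beta\eta_x}$, and a pole is detected no matter how small its residue is. Varying $\eta_x$ then shows that $\rho_x$ omits three values. Montel's theorem converts this into an estimate that does not depend on $x$.

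\subsection{Proof of Proposition \ref{P: normal}}

We begin with the omitted values.

\begin{lemma}\label{L: omitted}
Fix $\eta$ and $x\neq0$, and suppose that $G=\{a\in\R\mid\eta^{x,a}\in\mathcal A_D\}$ is uncountable. Then $\rho=\rho_x(\cdot\,;\eta)$ extends meromorphically to $D$. For all but countably many $a\in G$, the extension satisfies $\rho\neq-e^{-2\beta a}$ at every point of $D$.
\end{lemma}

\begin{proof}
For real $t$, let $M^\pm$ be the conditional expectation of $\sigma_0$ given $\sigma_x=\pm1$. These numbers do not depend on the field at $x$. Set $\Delta=M^+-M^-$ and $e_a=e^{2\beta a}$. Then
\begin{equation}\label{E: mobius}
F_a(t)\coloneqq m_0(t;\eta^{x,a})=M^+-\frac{\Delta}{1+\rho e_a}.
\end{equation}

We claim that $\Delta>0$, or equivalently that $\sigma_0$ and $\sigma_x$ have positive covariance. Condition on all spins outside a shortest lattice path from $0$ to $x$. The conditional means of $\sigma_0$ and $\sigma_x$ are increasing functions, so their covariance is nonnegative by FKG. The conditional covariance is that of the two ends of an Ising chain in finite fields. It is positive because the transfer matrices have positive determinant. This proves the claim.

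Choose distinct $a,b,c\in G$. By \eqref{E: mobius},
\[
Q\coloneqq\frac{(F_a-F_b)(e_a-e_c)}{(F_a-F_c)(e_a-e_b)}=\frac{1+\rho e_c}{1+\rho e_b},\qquad
\rho=\frac{Q-1}{e_c-Qe_b},
\]
and no denominator vanishes on $D\cap\Q$. Thus $\rho$ extends meromorphically. Solving \eqref{E: mobius} at $a$ and $b$ shows that $M^+$ and $\Delta$ do as well. By the identity theorem, \eqref{E: mobius} holds throughout $D$ for every $a\in G$.

Let $\Sigma\subseteq D$ consist of the zeros of $\Delta$ and the poles of $M^+$. This set is countable. For $a\in G$, every zero of $1+\rho e_a$ lies in $\Sigma$, since it would otherwise be a pole of $F_a$. At a given point of $\Sigma$, the equation $\rho=-e^{-2\beta a}$ has at most one real solution $a$, because $\operatorname{Re}\beta>0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P: normal}]
\textit{Step 1: The Family.} Choose disjoint compact intervals $U_1,U_2,U_3$ and a $\delta>0$ such that the nonatomic part of $\nu$ gives mass at least $\delta$ to each $U_i$. Let $\mathcal R$ consist of the meromorphic functions $\rho$ on $D$ for which there are $a_i\in U_i$ with $\rho\neq-e^{-2\beta a_i}$ everywhere, $i=1,2,3$.

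These three functions have distinct moduli at each point of $D$. Their cross-ratio with $\rho$ omits $0$, $1$, and $\infty$, so the cross-ratios form a normal family by Montel's theorem. Any sequence in $\mathcal R$ has a subsequence along which both the $a_i$ and the cross-ratios converge. Inverting the cross-ratio shows that this subsequence converges locally uniformly in the spherical metric. Hence $\mathcal R$ is normal.

\textit{Step 2: Finding a Pattern.} Membership in $\mathcal X$ does not depend on $\xi_0$. It therefore suffices to show that $\mathcal X$ meets each nonempty open set $\mathcal O\subseteq S^{\Z^d}$ that depends on finitely many coordinates other than the origin. Note that $\P(\mathcal O)>0$.

By martingale convergence, there is an event $\mathcal C$ of positive probability, depending on finitely many coordinates, with $\P(\mathcal A_D^c\mid\mathcal C)<\delta\,\P(\mathcal O)$. Let $\mathcal O_x=\{\eta\mid\eta_{x+\cdot}\in\mathcal O\}$. For $|x|$ large, the events $\mathcal C$ and $\mathcal O_x$ are independent, and neither depends on $\eta_x$. Thus $\P(\mathcal A_D^c\mid\mathcal C\cap\mathcal O_x)<\delta$. By Fubini's theorem, there is an $\eta\in\mathcal O_x$ for which the set $G$ of Lemma \ref{L: omitted} has $\nu(G)>1-\delta$. Each $G\cap U_i$ is then uncountable, and the lemma shows that $\rho_x(\cdot\,;\eta)$ extends to a member of $\mathcal R$. In other words, $\eta_{x+\cdot}\in\mathcal X\cap\mathcal O$.
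\end{proof}

\subsection{Proof of Theorem \ref{T: local}}

If $m_0(\cdot\,;\eta)$ is analytic at a point, then $\eta\in\mathcal A_D$ for a disc $D$ that contains the point and has rational center and radius. It is thus enough to prove the following statement.

\begin{prop}\label{P: null}
Assume that $\nu$ is not purely atomic. Then $\P(\mathcal A_D)=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $t=h$, $\beta\geq\beta_c$, and $D$ meets $-S$;
\item[(ii)] $t=\beta$, $S=\R$, and $D$ meets $[\beta_c,\infty)$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that $\P(\mathcal A_D)>0$, and let $\mathcal X$ be as in Proposition \ref{P: normal}.

\textit{Case (i).} Pick $h_0\in D\cap(-S)$. Choose $\xi^n\in\mathcal X$ converging pointwise to the constant $-h_0$, with $\xi^n_0=-h_0$. For real $h\neq h_0$, every limit point of the states $\langle\cdot\rangle_{\beta,h,\xi^n}$ is a Gibbs state in the uniform field $h-h_0$. By (F1), $m_0(h;\xi^n)\to m(h-h_0)$. Normality and \eqref{E: odds} now give a meromorphic function on $D$ that equals $m(h-h_0)$ at rational $h\neq h_0$. By continuity, the equality holds at all real $h\neq h_0$ in $D$. Since $m$ is bounded and odd, it follows that $m(s)=O(s)$ as $s\to0$. This contradicts (F2).

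\textit{Case (ii).} Fix a rational $\beta_1>\beta_c$ in $D$. A normal family is spherically equicontinuous. By \eqref{E: odds}, there is therefore a rational $\beta_2>\beta_1$ in $D$ such that
\begin{equation}\label{E: equicontinuity}
|m_0(\beta_1;\xi)-m_0(\beta_2;\xi)|\leq m^*(\beta_1)\quad\text{for all }\xi\in\mathcal X\text{ with }\xi_0=-h.
\end{equation}

Let $g:\Z^d\to\R$ be finitely supported with $g_0=0$, and let $\Lambda$ be a large cube centered at the origin. For $x\in\Lambda$, let $k_x$ be the number of neighbors of $x$ outside $\Lambda$. Choose $\xi^n\in\mathcal X$ with $\xi^n_0=-h$ such that $h+\xi^n_x\to g_x-Jk_x$ on $\Lambda$ and $\xi^n_x\to+\infty$ on the outer boundary of $\Lambda$. In the limit, the boundary spins equal $1$, and the terms $-Jk_x$ cancel their effect. Hence the bound \eqref{E: equicontinuity} holds for the model in $\Lambda$ with free boundary conditions and total field $g$. Let $\Lambda\uparrow\Z^d$, and write $\langle\cdot\rangle^f_\beta$ for the free state of the pure model. We obtain
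\begin{equation}\label{E: free bound}
|M_g(\beta_1)-M_g(\beta_2)|\leq m^*(\beta_1),\quad\text{where}\quad
M_g(\beta)=\frac{\langle\sigma_0e^{\beta\sum g_x\sigma_x}\rangle^f_\beta}{\langle e^{\beta\sum g_x\sigma_x}\rangle^f_\beta}.
\end{equation}

We now construct a field that selects opposite phases at the two temperatures. Let $g$ take the values $g_1,\dots,g_n$ at $n$ sites and vanish elsewhere. Move these sites away from one another and from the origin. By (F3),
\[
M_g(\beta)\to m^*(\beta)\tanh\sum_{i=1}^nT_\beta(g_i),\qquad
T_\beta(a)=\operatorname{artanh}\big(m^*(\beta)\tanh\beta a\big).
\]
As $a\to\infty$, the difference $T_\beta(\infty)-T_\beta(a)$ is comparable to $e^{-2\beta a}$. So $T_{\beta_1}$ and $T_{\beta_2}$ are not proportional on $(0,\infty)$, and there are $a,b>0$ and positive integers $k,l$ with
\[
kT_{\beta_1}(a)-lT_{\beta_1}(b)<0<kT_{\beta_2}(a)-lT_{\beta_2}(b).
\]
Use the value $a$ at $Nk$ sites and the value $-b$ at $Nl$ sites, and send $N\to\infty$. Then \eqref{E: free bound} gives $m^*(\beta_1)+m^*(\beta_2)\leq m^*(\beta_1)$, which is false.
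\end{proof}

\section{The Overlap for General Field Distributions}

In this section, we prove Theorem \ref{T: overlap}. A two-point law supplies only two omitted values, so Montel's theorem is not available. In its place we use a moment bound, which comes from the positive definiteness of the overlap. Throughout the section, $t=h$. Let $N_x(\eta)$ be the supremum over $D$ of the modulus of the extension of $m_x(\cdot\,;\eta)$, with $N_x=\infty$ if there is no extension.

\begin{lemma}\label{L: moment}
If $q_\beta$ is analytic at $(h_0,h_0)$, then $\E[N_0]<\infty$ for some disc $D$ centered at $h_0$.
\end{lemma}

\begin{proof}
A process is mean-square differentiable to all orders wherever its second-moment kernel is smooth, and differentiating the kernel gives the second moments of the derivatives. Hence $h\mapsto m_0(h)\in L^2(\P)$ is smooth near $h_0$, with
\[
\|m_0^{(n)}(h)\|_{L^2}^2=\partial_1^n\partial_2^nq_\beta(h,h)\leq(C^{n+1}n!)^2.
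\]
It is therefore the sum of its Taylor series $\sum X_n(h-h_0)^n$ near $h_0$, and $\|X_n\|_{L^2}\leq C^{n+1}$. On a disc of small radius $r$, this series almost surely defines an extension, and $\E[N_0]\leq\sum C^{n+1}r^n<\infty$.
\end{proof}

For a periodic environment $\xi$, let $\psi_\xi(h)$ denote the corresponding pressure.

\begin{prop}\label{P: periodic}
Suppose that $q_\beta$ is analytic at $(h_0,h_0)$. If $\xi$ and $\xi'$ are periodic environments whose values are atoms of $\nu$, then $\psi_\xi-\psi_{\xi'}$ is analytic at $h_0$.
\end{prop}

\begin{proof}
Let $D$ be as in Lemma \ref{L: moment}. Let $L_0$ be a common period, and let $B=\{x_1,\dots,x_V\}$ be a cube of side $L=2^nL_0$, so that $V=L^d$. Given $\eta$ outside $B$, define $\eta^i$, $0\leq i\leq V$, by using $\xi$ at $x_1,\dots,x_i$ and $\xi'$ on the rest of $B$. Each of these patterns on $B$ has probability at least $e^{-CV}$. Hence $\E[N_x(\eta^i)]\leq e^{CV}\E[N_0]$. Summing over $x\in B$ and $i$ and enlarging $C$, we find an $\eta$ such that $N_x(\eta^i)\leq e^{CV}$ for all $x\in B$ and all $i$.

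Set $c_i=\beta(\xi_{x_i}-\xi'_{x_i})$. For real $h$,
\[
R(h)\coloneqq\big\langle e^{\sum_ic_i\sigma_{x_i}}\big\rangle_{\beta,h,\eta^0}
=\prod_{i=1}^V\big(\cosh c_i+m_{x_i}(h;\eta^{i-1})\sinh c_i\big).
\]
The reciprocal of the $i$th factor is $\cosh c_i-m_{x_i}(h;\eta^i)\sinh c_i$. Thus $R$ has an extension to $D$ without zeros, and $|R|\leq e^{CV^2}$. Let $\Phi_L=V^{-1}\log R$, with the branch that is real on the real axis.

By the DLR equations, $R(h)$ is an average, over boundary conditions, of the ratio of the partition functions in $B$ with environments $\xi$ and $\xi'$. Therefore
\[
\Phi_L=\psi_\xi-\psi_{\xi'}+O(L^{-1})\quad\text{on }D\cap\R.
\]
Since $\operatorname{Re}\Phi_L\leq CL^d$ on $D$, the Borel--Carath\'eodory inequality gives $|\Phi_L|\leq CL^d$ on the concentric disc $D'$ of half the radius. Apply the two-constants theorem in the upper and lower halves of $D'$. With $\omega$ the harmonic measure of the real diameter, it yields
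\[
|\Phi_{2L}-\Phi_L|\leq CL^{-\omega+d(1-\omega)}.
\]
On a small disc around $h_0$ that does not depend on $L$, the right-hand side is at most $CL^{-1/2}$. So $\Phi_L$ converges uniformly there, and the limit extends $\psi_\xi-\psi_{\xi'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: overlap}]
For $\beta<\beta_c$, analyticity follows from Proposition \ref{P: high temperature}. If $\nu$ is not purely atomic, then (i) follows from Lemma \ref{L: moment} and Proposition \ref{P: null}.

If $\nu$ is purely atomic, then its atoms are dense in $S$. The singular set is closed, so we may assume that $-h_0$ is an atom. Take $\xi\equiv-h_0$, and let $\xi'$ be identically equal to a different atom. At $h_0$, the function $\psi_{\xi'}$ is analytic by (F1), while $\psi_\xi$ is not by (F2). Proposition \ref{P: periodic} gives (i).

For (ii), take $\xi_x=(-1)^{x_1+\dots+x_d}\epsilon$ and $\xi'\equiv\epsilon$. At $h=0$, flipping the spins on one sublattice turns the model with environment $\xi$ into the antiferromagnet in the uniform field $\epsilon$. Dobrushin \cite{Dob} proved that this model has more than one Gibbs state when $\epsilon<2dJ$ and $\beta$ is large. The plus and minus states for $\xi$ are then distinct. They are periodic and stochastically ordered, so their magnetization densities differ, and $\psi_\xi$ has a corner at $0$. We conclude as before.
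\end{proof}

\section{The Pressure at the Edge of the Support}

This section is devoted to Theorem \ref{T: pressure}. For a finite set $A\subseteq\Z^d$, let $\partial A$ be its nearest-neighbor edge boundary, and write $z^A=\prod_{x\in A}z_x$. Define
\[
\mathcal Z_\Lambda(u,z)=\sum_{A\subseteq\Lambda}u^{|\partial A|}z^A.
\]
We use the variables
\[
u=e^{-2\beta J},\qquad t=2\beta(h+a_*),\qquad\zeta_x=e^{-2\beta(\eta_x-a_*)}\in(0,1].
\]
Describing a configuration by its set of minus spins gives
\[
\psi=\beta(dJ+h+\E[\eta_0])+p(u,t),\qquad
p(u,t)=\lim_{\Lambda\uparrow\Z^d}|\Lambda|^{-1}\E[\log\mathcal Z_\Lambda(u,e^{-t}\zeta)].
\]

We recall the cluster expansion as a formal power series in $u$; see \cite[Chapter 5]{FV}. A \emph{droplet} is a finite, nonempty, connected subset of $\Z^d$. For a tuple $\mathbf A=(A_1,\dots,A_j)$ of droplets, join two indices if the corresponding droplets are within graph distance one. Let $\varphi(\mathbf A)=\frac1{j!}\sum_G(-1)^{|G|}$, where $G$ runs over the connected spanning subgraphs of this graph and $|G|$ counts edges. The tree bound gives $|\varphi(\mathbf A)|\leq j^{j-2}/j!\leq e^j$. If the droplets have a common site, then $\varphi(\mathbf A)=(-1)^{j-1}/j$. With $|\partial\mathbf A|=\sum_i|\partial A_i|$, one has
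\[
\log\mathcal Z_\Lambda(u,z)=\sum_{j\geq1}\ \sum_{A_1,\dots,A_j\subseteq\Lambda}\varphi(\mathbf A)\,u^{|\partial\mathbf A|}\prod_iz^{A_i}.
\]
Let $n_x$ be the number of indices $i$ with $x\in A_i$. The coefficient of $u^m$ in $|\Lambda|^{-1}\E[\log\mathcal Z_\Lambda(u,e^{-t}\zeta)]$ converges to
\begin{equation}\label{E: coefficients}
P_m(t)=\sum_{\mathbf A:\,|\partial\mathbf A|=m}\varphi(\mathbf A)\prod_xe^{-tn_x}\E[\zeta_0^{n_x}],
\end{equation}
where tuples are counted up to a common translation. There are finitely many nonzero terms, so $P_m$ is entire.

The theorem rests on two propositions. The first implies that $\sum P_m(t)u^m$ converges in a fixed disc for all $t\geq0$. The second shows that it diverges just to the left of $t=0$.

\begin{prop}\label{P: zero free}
There is a $u_0=u_0(d)\in(0,1)$ such that $\mathcal Z_\Lambda(u,z)\neq0$ for every cube $\Lambda$, every $z\in[0,1]^\Lambda$, and every complex $u$ with $|u|\leq u_0$.
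\end{prop}

\begin{prop}\label{P: divergence}
For all but countably many $s>0$,
\[
\limsup_{m\to\infty}|P_m(-s)|^{1/m}=\infty.
\]
\end{prop}

To combine them, we use Bernstein's method for separately analytic functions, as developed by Siciak \cite{Si}.

\begin{proof}[Proof of Theorem \ref{T: pressure}]
Let $t\geq0$. By Proposition \ref{P: zero free}, $|\Lambda|^{-1}\log\mathcal Z_\Lambda$ is holomorphic in $|u|<u_0$. It vanishes at $u=0$, and its real part is at most $\log2$. By the Borel--Carath\'eodory inequality, its modulus is at most $2$ for $|u|<u_0/2$. Vitali's theorem shows that $p(\cdot,t)$ extends to this disc, with $|p|\leq2$ and Taylor coefficients $P_m(t)$.

Define $K_0$ by $e^{-2K_0}=u_0/4$. For $j\geq1$, let $E_j$ be the set of $u\in[0,u_0/4]$ for which the restriction of $p(u,\cdot)$ to $[0,1/j]$ has a holomorphic extension to $|t|<2/j$ that is bounded by $j$. Each $E_j$ is compact. If the continuation in the theorem exists, then $u\in E_j$ for some $j$. Countable unions and conformal images of polar sets are polar, so it suffices to show that each $E_j$ is polar.

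Suppose that $E_j$ is not polar. Expand in Chebyshev polynomials on $[0,1/j]$:
\[
p(u,t)\sim\sum_{n\geq0}c_n(u)\,\mathsf T_n(1-2jt).
\]
The coefficients are holomorphic in $|u|<u_0/2$, with $|c_n|\leq4$. The Bernstein ellipse of $[0,1/j]$ with parameter $2$ lies in $|t|<2/j$, so $|c_n|\leq2j\,2^{-n}$ on $E_j$. Since $E_j$ is not polar, its harmonic measure in the domain $\{|u|<u_0/2\}\setminus E_j$ is at least some $\omega>0$ on the circle $|u|=u_0/3$. The two-constants theorem \cite[Section 4.3]{R} gives $|c_n|\leq4j\,2^{-\omega n}$ on that circle.

The $n$th Chebyshev coefficient of $P_m$ is the coefficient of $u^m$ in $c_n$. By Cauchy's estimate, it is at most $4j\,2^{-\omega n}(3/u_0)^m$ in modulus. As $P_m$ is entire, its Chebyshev series converges to it everywhere. Hence $|P_m(-s)|\leq C(3/u_0)^m$ for all $m$ and all sufficiently small $s>0$. This contradicts Proposition \ref{P: divergence}.
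\end{proof}

\subsection{Contours}

The proof of Proposition \ref{P: zero free} follows Zahradn\'ik's approach to Pirogov--Sinai theory \cite{Z}, which Borgs and Imbrie \cite{BI} adapted to complex weights. Because the field is inhomogeneous, we classify contours by the total field that they enclose. The geometric definitions below use a cycle space argument from \cite{T}.

A \emph{$*$-edge} is a pair of sites at $\ell^\infty$-distance one. Let $\partial_*A$ be the set of $*$-edges with exactly one endpoint in $A$. Call two $*$-edges adjacent if they lie in a common triangle of $*$-edges. A \emph{contour} is a nonempty connected set of the form $\gamma=\partial_*I_\gamma$ with $I_\gamma$ finite. Let $\bar I_\gamma$ be the union of $I_\gamma$ and the endpoints of the edges of $\gamma$. Write $\ell(\gamma)$ for the number of edges in $\gamma$, and set $|\gamma|=|\partial I_\gamma|$.

\begin{lemma}\label{L: contours}
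Splitting $\partial_*A$ into components is a bijection from finite sets $A$ onto finite families of disjoint contours. Two contours $\gamma,\gamma'$ are disjoint if and only if $\bar I_\gamma\subseteq I_{\gamma'}$, or $\bar I_{\gamma'}\subseteq I_\gamma$, or $\bar I_\gamma\cap I_{\gamma'}=\emptyset$.
\end{lemma}

\begin{proof}
A triangle contains zero or two edges of $\partial_*A$, and the same is true for each component of $\partial_*A$. Triangles generate the cycle space, so each component is the boundary of a set. This set can be taken finite because $d\geq2$. Conversely, disjoint contours cannot meet the same triangle. They are therefore the components of the boundary of the symmetric difference of their interiors.

Each of the three relations clearly implies disjointness. Suppose now that $\gamma$ and $\gamma'$ are disjoint. By connectedness, the endpoints of $\gamma$ lie all inside or all outside $I_{\gamma'}$, and likewise with the roles exchanged. If both lie outside, then $I_\gamma\cap I_{\gamma'}$ has no boundary and is empty. If $\gamma$ lies inside and $\gamma'$ lies outside, the same holds for $I_\gamma\setminus I_{\gamma'}$, and the reverse case is symmetric. If both lie inside, then $I_\gamma\cup I_{\gamma'}$ has no boundary, which is impossible.
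\end{proof}

Each edge of $\gamma$ shares a unit cube with an edge of $\partial I_\gamma$, so $\ell(\gamma)\leq C|\gamma|$. Moreover, at most $C^\ell$ contours have $\ell$ edges and contain a given site in $\bar I_\gamma$. We can thus fix $u_0$ so small that $b(\gamma)=2u_0^{|\gamma|}$ satisfies
\begin{equation}\label{E: peierls}
\sum_{\gamma:\,x\in\bar I_\gamma}b(\gamma)e^{\ell(\gamma)}\leq\frac1{20}\quad\text{for each }x\in\Z^d.
\end{equation}

For a finite set $\cL$ of contours, let $\Xi(\cL;w)$ be the sum of $\prod_\gamma w(\gamma)$ over all families of disjoint contours in $\cL$. By \eqref{E: peierls}, the sum of $b(\gamma')e^{\ell(\gamma')}$ over the contours meeting $\gamma$ is at most $\ell(\gamma)$. Under this condition, the Koteck\'y--Preiss theorem \cite{KP} states that $\Xi\neq0$ whenever $|w|\leq b$, and that deleting the contours that meet $\gamma$ changes $\log\Xi$ by at most $\ell(\gamma)$. Consequently, $|\partial\log\Xi/\partial w(\gamma)|\leq e^{\ell(\gamma)}$, and for $|w|,|w'|\leq b$,
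\begin{equation}\label{E: lipschitz}
|\log\Xi(\cL;w)-\log\Xi(\cL;w')|\leq\sum_{\gamma\in\cL}|w(\gamma)-w'(\gamma)|e^{\ell(\gamma)}.
\end{equation}

\subsection{Proof of Proposition \ref{P: zero free}}

Fix $|u|\leq u_0$ and $z\in[0,1]^{\Z^d}$. For a finite set $V$, let
\[
\cL(V)=\{\gamma\mid\bar I_\gamma\subseteq V\},\qquad H(V)=\sum_{x\in V}(1-z_x).
\]
Given a family of disjoint contours in $\cL(V)$, let $A$ be the symmetric difference of their interiors. Define $Z^+(V)$ and $Z^-(V)$ as the sums, over all such families, of $z^A\prod u^{|\gamma|}$ and $z^{V\setminus A}\prod u^{|\gamma|}$, respectively. If $V$ is the cube $\Lambda$ enlarged by one layer, then $Z^+(V)=\mathcal Z_\Lambda(u,z)$. The proposition is therefore contained in the next lemma.

\begin{lemma}
For each finite $V$, we have $Z^+(V)\neq0$, and the ratio $R(V)=Z^-(V)/Z^+(V)$ satisfies $|R(V)|\leq1$. If $H(V)\leq\frac14$, then also $|R(V)-1|\leq2H(V)$.
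\end{lemma}

\begin{proof}
We use induction on $|V|$. The empty set is trivial, and the induction hypothesis applies to $I_\gamma$ for each $\gamma\in\cL(V)$.

\textit{Step 1: Contour Weights.} Call $\gamma$ \emph{light} if $H(I_\gamma)\leq\frac14$, and \emph{heavy} otherwise. Set $w^+(\gamma)=u^{|\gamma|}R(I_\gamma)$. Set $w^-(\gamma)=u^{|\gamma|}/R(I_\gamma)$ for light $\gamma$ and $w^-(\gamma)=0$ for heavy $\gamma$. In both cases, the induction hypothesis gives
\[
|w^\pm(\gamma)|\leq b(\gamma),\qquad|w^+(\gamma)-w^-(\gamma)|\leq3H(I_\gamma)b(\gamma).
\]
For $W\subseteq V$, write $\Xi^\pm(W)=\Xi(\cL(W);w^\pm)$. Insert the last bound into \eqref{E: lipschitz}, expand $H(I_\gamma)$ as a sum over sites, and apply \eqref{E: peierls}. The result is
\begin{equation}\label{E: comparison}
|\log\Xi^-(W)-\log\Xi^+(W)|\leq\tfrac12H(W).
\end{equation}

Sum over outermost contours, use $u^{|\gamma|}Z^-(I_\gamma)=w^+(\gamma)Z^+(I_\gamma)$, and iterate. This gives $Z^+(W)=\Xi^+(W)\neq0$. A contour inside a light contour is light. The same iteration thus shows that the families without heavy contours contribute $z^W\Xi^-(W)$ to $Z^-(W)$.

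If $H(V)\leq\frac14$, then all contours in $\cL(V)$ are light, so $R(V)=z^Ve^\theta$ with $|\theta|\leq H(V)/2$. Since $0\leq1-z^V\leq H(V)$, we obtain $|R(V)-1|\leq2H(V)$.

\textit{Step 2: Heavy Contours.} In general, decompose $Z^-(V)$ according to the outermost heavy contours $\gamma_1,\dots,\gamma_n$, where $n\geq0$. Write $I_i=I_{\gamma_i}$ and $E=V\setminus\bigcup I_i$. By Lemma \ref{L: contours},
\[
Z^-(V)=\sum_{\{\gamma_i\}}z^E\,\Xi^-(E)\prod_iu^{|\gamma_i|}\Xi^+(I_i).
\]
Since $z^E\leq e^{-H(E)}$, \eqref{E: comparison} implies that $|z^E\Xi^-(E)|\leq e^{-H(E)/2}|\Xi^+(E)|$.

The product $\Xi^+(E)\prod_i\Xi^+(I_i)$ is obtained from $\Xi^+(V)$ by setting $w^+(\gamma)=0$ whenever $\gamma$ meets or surrounds some $\gamma_i$. For such a $\gamma$, the set $\bar I_\gamma$ contains one of the at most $2\ell(\gamma_i)$ endpoints of $\gamma_i$. By \eqref{E: peierls} and \eqref{E: lipschitz}, the logarithm changes by at most $\sum_i\ell(\gamma_i)$. Hence
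\begin{equation}\label{E: ratio bound}
|R(V)|\leq\sum_{\{\gamma_i\}}e^{-H(E)/2}\prod_i\tfrac12b(\gamma_i)e^{\ell(\gamma_i)}.
\end{equation}

\textit{Step 3: Summation.} Let $\Pi\subseteq V$ be a random set that contains each $x$ independently with probability $1-e^{-(1-z_x)/2}$. It misses $E$ with probability $e^{-H(E)/2}$. Since $\gamma_i$ is heavy, it meets $I_i$ with probability at least $1-e^{-1/8}>\frac1{10}$. These events are independent, so \eqref{E: ratio bound} is at most the expectation of
\[
\Theta(\Pi)=\sum_{\{\gamma_i\}}\prod_i5b(\gamma_i)e^{\ell(\gamma_i)}.
\]
Here the sum runs over families in $\cL(V)$ whose interiors are pairwise disjoint, cover $\Pi$, and each meet $\Pi$. We have $\Theta(\emptyset)=1$. If $x\in\Pi$, then singling out the contour around $x$ gives
\[
\Theta(\Pi)\leq\sum_{\gamma:\,x\in I_\gamma}5b(\gamma)e^{\ell(\gamma)}\,\Theta(\Pi\setminus I_\gamma).
\]
By \eqref{E: peierls} and induction on $|\Pi|$, $\Theta\leq1$. Thus $|R(V)|\leq1$.
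\end{proof}

\subsection{Proof of Proposition \ref{P: divergence}}

When $s$ is small, a single large droplet contributes little to $P_m(-s)$, because the field favors it only in a rare environment. A stack of $k$ copies of the droplet gains $k$ times as much from the field, while the cost of the environment is paid only once. Such stacks resemble the instantons of the replica calculations in \cite{PD,Do}. We show that one value of $k$ dominates a suitable truncation of the series, so that the leading terms all have the same sign.

\begin{proof}[Proof of Proposition \ref{P: divergence}]
\textit{Step 1: Choice of Scales.} Let
\[
r=\frac d{d-1},\qquad g(n)=sn+\log\E[\zeta_0^n].
\]
The essential supremum of $\zeta_0$ is $1$. Hence $g(0)=0$, $g(n+1)\leq g(n)+s$, and $g(n)/n\to s$. In particular, $\kappa=\max_{n\geq1}g(n)/n^r$ is attained and positive. A tie between two given values of $n$ occurs for only one $s$. After discarding countably many $s$, we may assume that the maximizer $k$ is unique. Since $g(n)/n^r\to0$, there is then a $c>0$ such that
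\begin{equation}\label{E: gap}
g(k)=\kappa k^r,\qquad g(n)\leq(\kappa-c)n^r\quad\text{for }n\neq k.
\end{equation}

For a large integer $L$, set
\[
M=2dkL^{d-1},\qquad\lambda=\frac{g(k)}{4dk},\qquad F_L=\sum_{m=1}^MP_m(-s)e^{-\lambda Lm}.
\]
If $|P_m(-s)|\leq C^m$ for all $m$, then $F_L\to0$. We will prove instead that $|F_L|\to\infty$. By \eqref{E: coefficients},
\[
F_L=\sum_{|\partial\mathbf A|\leq M}\varphi(\mathbf A)W(\mathbf A),\qquad
W(\mathbf A)=\exp\Big(\sum_xg(n_x)-\lambda L|\partial\mathbf A|\Big).
\]
The tuple made of $k$ copies of one cube of side $L$ has $|\partial\mathbf A|=M$ and weight $e^{g(k)L^d/2}$.

\textit{Step 2: Removing Small Droplets.} Fix $\delta\in(0,1)$ with $s\delta^{1/(d-1)}\leq\lambda/2$. Call a droplet $A$ \emph{small} if $|\partial A|\leq\delta L^{d-1}$, and \emph{large} otherwise. We use the isoperimetric inequality
\begin{equation}\label{E: isoperimetry}
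|A|^{1/r}\leq\frac{|\partial A|}{2d},
\end{equation}
which follows from the Loomis--Whitney inequality \cite{LW}. For a small droplet, it gives $s|A|\leq s|\partial A|^r\leq\lambda L|\partial A|/2$. Adding a small droplet $A$ to a tuple therefore multiplies $W$ by at most $e^{-\lambda L|\partial A|/2}$.

Represent each translation class by the tuple whose first large droplet has its lexicographically smallest site at the origin. If there is no large droplet, use the first droplet. When $\varphi(\mathbf A)\neq0$, the union of the droplets is connected and has at most $M$ boundary edges, so it lies in $[-M,M]^d$. A droplet is determined by its boundary, so at most $L^{Cm}$ droplets in this box have $m$ boundary edges. It follows that
\[
\theta_L\coloneqq\sum_{A\subseteq[-M,M]^d\text{ small}}e^{-\lambda L|\partial A|/2}\to0.
\]
It also follows that the box contains at most $2^ML^{CM}=e^{o(L^d)}$ tuples with $|\partial\mathbf A|\leq M$.

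Group the terms of $F_L$ according to the subtuple $\mathbf B$ of large droplets. Its length $j$ is at most $2dk/\delta$. The terms with at least one small droplet contribute, in absolute value, at most
\[
W(\mathbf B)\sum_{i\geq1}\binom{i+j}ie^{i+j}\theta_L^i\leq(2e)^jW(\mathbf B)\sum_{i\geq1}(2e\theta_L)^i,
\]
where $W(\emptyset)=1$. Hence, with errors that are uniform in $\mathbf B$,
\begin{equation}\label{E: large droplets}
F_L=o(1)+\sum_{\mathbf B}\big(\varphi(\mathbf B)+o(1)\big)W(\mathbf B).
\end{equation}
The sum runs over the nonempty tuples of large droplets in $[-M,M]^d$, normalized as above, with $|\partial\mathbf B|\leq M$.

\textit{Step 3: The Leading Terms.} Call $\mathbf B$ \emph{regular} if it has length $k$ and its droplets have a common site. We claim that there is a $c'>0$ such that, for large $L$, every irregular tuple in \eqref{E: large droplets} satisfies
\begin{equation}\label{E: irregular}
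W(\mathbf B)\leq e^{(g(k)/2-c')L^d}.
\end{equation}
Otherwise, there are irregular tuples along a sequence $L\to\infty$ for which $\liminf L^{-d}\log W\geq g(k)/2$. Pass to a subsequence on which the length $j$ is constant and the following limits exist:
\begin{gather*}
v_i=\lim\frac{|B_i|}{L^d},\qquad\pi_i=\lim\frac{|\partial B_i|}{2dL^{d-1}}>0,\\
X=\lim L^{-d}\sum_xn_x^r,\qquad Y=\lim L^{-d}\sum_{x:\,n_x\neq k}n_x^r.
\end{gather*}
Let $\alpha=k^{-1}\sum_i\pi_i\leq1$. Minkowski's inequality and \eqref{E: isoperimetry} give
\[
X^{1/r}\leq\sum_iv_i^{1/r}\leq\sum_i\pi_i=\alpha k.
\]
Together with \eqref{E: gap}, this yields
\[
\frac{g(k)}2\leq\kappa X-cY-\frac{\alpha g(k)}2\leq g(k)\Big(\alpha^r-\frac\alpha2\Big)-cY\leq\frac{\alpha g(k)}2-cY.
\]
Equality must hold throughout. Thus $\alpha=1$, $Y=0$, $X=k^r$, and $v_i^{1/r}=\pi_i>0$ for each $i$.

Let $N=\{x\mid n_x=k\}$. From $Y=0$ and $X=k^r$, we get $|N|=(1+o(1))L^d$ and $\sum_i|B_i\setminus N|=o(L^d)$. Therefore $v_i\leq1$ and $\sum_iv_i=k=\sum_iv_i^{1/r}$. Since $v^{1/r}>v$ on $(0,1)$, every $v_i$ equals $1$, and $j=k$. Each $B_i$ then contains all but $o(L^d)$ sites of $N$, so $\mathbf B$ is eventually regular. This contradiction proves \eqref{E: irregular}.

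Every regular tuple has $\varphi=(-1)^{k-1}/k$. For large $L$, the regular terms of \eqref{E: large droplets} thus have a common sign, and they include the stack of cubes. Consequently,
\[
|F_L|\geq\frac1{2k}e^{g(k)L^d/2}-e^{(g(k)/2-c'+o(1))L^d}-o(1)\to\infty.\qedhere
\]
\end{proof}

\section*{Appendix: Analyticity Above the Critical Temperature}

In this appendix, we prove Proposition \ref{P: high temperature}. The argument is an induction of the kind used to derive analyticity from mixing; compare \cite{DS,SS}.

Fix $\beta_0<\beta_c$ and $h_0\in\R$. By \cite[Theorem 1.1]{DSS}, in any finite volume and any real field, flipping a boundary spin at $y$ changes the mean of $\sigma_x$ by at most twice the zero-field correlation of $\sigma_x$ and $\sigma_y$ with free boundary conditions. That correlation decays exponentially in $|x-y|$ \cite{ABF}. We can therefore fix $r\geq1$ such that, in a monotone coupling of the two measures, the expected number of disagreements on the sphere $\{|x-y|_\infty=r\}$ is at most $\frac1{16}$. Let $n$ be the size of this sphere, and choose $\epsilon>0$ with $(1+\epsilon)^n\leq\frac54$.

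\begin{proof}[Proof of Proposition \ref{P: high temperature}]
For a finite set $\Lambda$ and a boundary condition $\tau$, define
\[
Y_\Lambda^\tau=\sum_{\sigma\in\{\pm1\}^\Lambda}\ \prod_{x\in\Lambda}\frac{1+\sigma_x\tanh\beta(h+\eta_x)}2\prod_{xy\cap\Lambda\neq\emptyset}e^{\beta J\sigma_x\sigma_y}.
\]
Let $\bar Y_\Lambda^\tau$ be its value at $(\beta_0,h_0)$, let $\mu^\tau$ be the corresponding Gibbs measure, and set $X_\Lambda^\tau=Y_\Lambda^\tau/\bar Y_\Lambda^\tau$. As $(\beta,h)\to(\beta_0,h_0)$ in $\mathbb C^2$, each site and edge factor converges uniformly in $\eta$. We claim that, on a neighborhood that does not depend on $\eta$ or $\Lambda$,
\[
X_\Lambda^\tau\neq0\quad\text{and}\quad|X_\Lambda^\tau/X_\Lambda^{\tau'}-1|\leq\epsilon
\]
whenever $\tau$ and $\tau'$ differ at a single site $y\notin\Lambda$.

We use induction on $|\Lambda|$, starting from $X_\emptyset=1$. We may assume that $y$ is adjacent to $\Lambda$. Let $\Delta=\{x\in\Lambda\mid|x-y|_\infty\leq r\}$. For a configuration $\omega$ on $\Delta$, set $G(\omega)=X_{\Lambda\setminus\Delta}^{\tau\omega}/X_{\Lambda\setminus\Delta}^{\tau+}$. Neither numerator nor denominator depends on $\tau_y$, and $G$ depends only on the spins of $\omega$ on the sphere. By induction, $|G-1|\leq\frac14$, and flipping one spin changes $G$ by at most $2\epsilon$. Summing first over the spins in $\Lambda\setminus\Delta$ gives
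\[
\frac{X_\Lambda^\tau}{X_{\Lambda\setminus\Delta}^{\tau+}}=\sum_\omega\big(\mu^\tau(\omega)+o(1)\big)G(\omega).
\]
The error is uniform as $(\beta,h)\to(\beta_0,h_0)$, because it involves a bounded number of site and edge factors and $\bar Y_{\Lambda\setminus\Delta}^{\tau\omega}/\bar Y_\Lambda^\tau\leq C(r)$. On a sufficiently small neighborhood, the right-hand side has modulus at least $\frac12$. By the coupling, replacing $\tau$ with $\tau'$ changes it by at most $\epsilon/8+o(1)\leq\epsilon/2$. This proves the claim.

Now let $\Lambda$ be a large cube around the origin. The same decomposition with $\Delta=\{0\}$ expresses the finite-volume magnetization as
\[
\frac{\sum_{\omega=\pm1}\omega\,(\mu^\tau(\sigma_0=\omega)+o(1))\,G(\omega)}{\sum_{\omega=\pm1}(\mu^\tau(\sigma_0=\omega)+o(1))\,G(\omega)},\qquad|G-1|\leq\epsilon.
\]
These functions are holomorphic and uniformly bounded on a fixed neighborhood. For plus boundary conditions, they converge to $m_0$ at real points. Vitali's theorem completes the proof.
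\end{proof}

\end{document}
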